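\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\B{\mathbb{B}}
\newcommand\DD{\mathbb{D}}
\renewcommand\P{\mathbb{P}}
\newcommand\SC{\mathscr{C}}
\newcommand\SR{\mathscr{R}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand\step[1]{\smallbreak\noindent{\bf Step #1\ }}

\begin{document}

\title[Ricci curvature and Lipschitz images of Wiener measure]
{Ricci curvature bounds and Lipschitz images of Wiener measure}
\author{Claude}
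\date{Autonomous unpublished manuscript}

\keywords{Ricci curvature, Lipschitz transport map, Caffarelli's contraction theorem,
Wiener space, horizontal diffusion}

\begin{abstract}\noindent
We show that Caffarelli's contraction theorem has no analogue under a lower Ricci
bound, even if one allows an arbitrary constant and a Gaussian source of arbitrary
dimension. For every $d\ge5$ and every $L$ there is a metric on $S^d$ with
$\Ric\ge g$ whose normalized volume is not an $L$-Lipschitz image of any Gaussian
measure, Wiener measure included. The same happens for weighted metrics on $\R^3$
close to Gauss space, and already at the level of a fixed moment of the derivative.
Thus E.~Milman's contraction conjectures fail with every constant. The obstruction is
a dimension-free lower bound for the law of a Wiener functional, proved by a
topological filling argument. We also show that horizontal diffusion, which moves a
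curve of starting points with a derivative bounded in terms of Ricci curvature, has
no counterpart for families with three parameters.
\end{abstract}

\maketitle
\tableofcontents

\section{Preliminaries}\label{S1}

Let $M$ be a complete Riemannian manifold with $\Ric\ge kg$. Can Brownian motion on
$M$ be realized as a Lipschitz function of its starting point, or of a Gaussian
noise, with a constant that depends only on $k$, the time and the dimension? In
$\R^d$ the process $x+B_t$ has both properties. On a compact manifold the solution
of a stochastic differential equation is differentiable in both senses, but its
derivative contains a martingale term which the Ricci curvature does not control.
The question is whether a better construction removes this term.

When the starting point runs along a curve $u\mapsto\varphi(u)$, it does. Arnaudon,
Coulibaly and Thalmaier \cite{ACT} constructed a family $X_t(u)$ of Brownian motions
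started at $\varphi(u)$, the \emph{horizontal diffusion}, whose derivative in $u$ is
the damped parallel transport of $\dot\varphi(u)$. In particular
\begin{equation}\label{horiz}
|\partial_uX_t(u)|\le e^{-kt/2}\,|\dot\varphi(u)|\qquad\text{almost surely.}
\end{equation}
This gives contraction of the heat flow in all Wasserstein distances, also for
moving metrics, and it replaces the filtering of redundant noise of \cite{ELL}.

For the dependence on the noise, the model is Caffarelli's theorem \cite{Caf}. A
probability measure $e^{-V}dx$ on $\R^d$ with $\Hess V\ge\mathrm{Id}$ is the image of
the standard Gaussian measure under a $1$-Lipschitz map; Kim and Milman \cite{KM}
obtained such a map from the heat flow. The Gaussian isoperimetric, logarithmic
Sobolev and concentration inequalities pass to Lipschitz images. They also hold on
every weighted manifold whose Bakry--\'Emery tensor is at least $g$ \cite{BL,BGL}, and
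one would like to explain this by a transport map. E.~Milman \cite{Mil} conjectured
that a contraction from Gauss space exists for such weighted manifolds when they are
diffeomorphic to $\R^d$. He also conjectured that every metric on $S^d$ with
$\Ric\ge(d-1)g$ is the target of a contraction from the unit sphere which preserves
normalized volume. Lipschitz maps have been constructed under further curvature
assumptions \cite{FMS,Ser}. For Euclidean targets, Mikulincer and Shenfeld \cite{MS}
showed that much is gained by taking Wiener space as the source and by accepting
moment bounds on the derivative.

Counterexamples to Milman's conjectures with the sharp constant $1$, based on
eigenvalue comparison, have been announced by Aryan \cite{Ary}. Eigenvalues cannot
decide the matter once a constant is allowed. They are bounded below by those of the
sphere up to a dimensional factor, and for an infinite-dimensional Gaussian source
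the comparison reduces to Lichnerowicz's inequality. The remaining question is
whether \emph{some} constant and \emph{some} Gaussian source will do.

We show that the answer is no. Our main result, Theorem~\ref{Tmain}, provides an
exponent $p<\infty$ with the following property.
\begin{quote}
\emph{For every $d\ge5$ and every $L$ there is a smooth metric on $S^d$ with
$\Ric\ge g$ such that every map $T$ from a Gaussian space of any dimension, finite or
infinite, whose law is the normalized volume satisfies $\|DT\|_p>L$.}
\end{quote}
The same holds for the law of Brownian motion at a fixed time, and for weighted
metrics on $\R^3$ which are small perturbations of Gauss space.

The proof compares two facts. In Section~\ref{S2} we show that if an $\R^3$-valued
Wiener functional has a bounded derivative and a bounded density, then this density
cannot be very small near all points of a fine lattice. The mesh does not depend on
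the dimension of the noise. We obtain this by running Gromov's filling argument for
topological overlap \cite{Gro} (see also \cite{DKW}) on Gaussian random simplices. In
Section~\ref{S3} we show that positive Ricci curvature does allow the density to be
very small near any finite set. The holes are cone points at which a collapsed sphere
factor shrinks like a small power of the distance. This mechanism comes from the work
of Hupp, Naber and Wang \cite{HNW}, where it serves to create topology in Ricci limit
spaces. We need no change of topology, and we give an explicit construction.

Section~\ref{S4} contains the main theorem and its consequences. There we also prove
that Ricci bounds give no Lipschitz transport from the volume to its log-Lipschitz
perturbations. In Section~\ref{S5} we return to \eqref{horiz} and show that, with
three parameters instead of one, it fails with every constant. Our examples say
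nothing about unweighted manifolds of dimension at most four, about non-collapsed
manifolds, or about families with two parameters.

\section{A lower bound for the law of a Wiener functional}\label{S2}

By a Gaussian space we mean an abstract Wiener space $(W,H,\P)$, possibly of finite
dimension. We write $D$ for the derivative along $H$ and $\DD^{1,p}$ for the
corresponding Sobolev space, that is, the closure of the bounded smooth cylindrical
functions. For $F$ with values in $\R^3$, $|DF|$ is the Hilbert--Schmidt norm.
Euclidean balls are denoted by $B(z,r)$. In this section $C$ stands for universal
constants.

\begin{thm}\label{Tdens}
There is a universal constant $c>0$, and for all $A,L\ge1$ there is
$\delta_0(A,L)>0$, with the following property. Let $12\le p<\infty$ and let
$F\in\DD^{1,p}(\R^3)$ be defined on any Gaussian space. Assume that $\|DF\|_p\le L$
and that the law of $F$ has a density bounded by $A$. Then for every
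$\delta\le\delta_0$ there is a point $z\in\delta\Z^3$ such that
\begin{equation}\label{lower}
\P\{|F-z|<r\}^{1-3/p}\ge c\,(r/L)^3\qquad\text{for all }0<r\le c\delta .
\end{equation}
\end{thm}

\begin{remark}
No assumption is made on the Malliavin matrix of $F$. The upper bound on the density
takes its place, and it cannot be dropped, as constant maps show. Since the dimension
of the noise is unrestricted, $\delta_0$ cannot be obtained from the Arzel\`a--Ascoli
theorem.
\end{remark}

\begin{proof}[Proof of Theorem~\textup{\ref{Tdens}}]
The constants $c$ and $\delta_0$ will be fixed in Step~4. Suppose that for each
$z\in\delta\Z^3$ inequality \eqref{lower} fails at some radius $r_z\le c\delta$.
Since $\P\{|F-z|<c\delta\}\to0$ as $|z|\to\infty$, we may take $r_z=c\delta$ for all
but finitely many $z$. Then $r_{\min}=\inf_zr_z$ is positive.

\step1 \emph{Reduction to a smooth submersion.}
Choose bounded smooth cylindrical functions $F_k\to F$ in $\DD^{1,p}$. Let $U$ be the
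vector of the images of three new independent standard Gaussian variables under their
distribution function. It is uniform on $(0,1)^3$ and $|DU|\le1$. Fix
$0<\tau\le\min(1/2,r_{\min}/6)$ and put $\tilde F=F_k+\tau U$. The density of
$\tilde F$ at a point $y$ is
\[
\tau^{-3}\,\P\{F_k\in y-(0,\tau)^3\}\le 8A+\tau^{-3}\,\P\{|F_k-F|>\tau/2\},
\]
and
\[
\P\{|\tilde F-z|<r_z/2\}\le\P\{|F-z|<r_z\}+\P\{|F_k-F|>\tau\}.
\]
Take $k$ large and write $F$ for $\tilde F$. We are reduced to a bounded smooth
submersion $F\colon\R^N\to\R^3$, with $\R^N$ carrying the standard Gaussian measure,
such that $\|DF\|_p\le2L$, the density of $F$ is at most $9A$, and
\begin{equation}\label{small}
\P\{|F-z|<r_z/2\}^{1-3/p}\le2c\,(r_z/L)^3\qquad\text{for all }z\in\delta\Z^3.
\end{equation}

\step2 \emph{Cochains on Gaussian space.}
For $j\ge0$ let $\SC^j$ be the space of measurable functions
$(\R^N)^{j+1}\to\Z/2\Z$, modulo null sets. For $f\in\SC^j$ let $\|f\|$ be the
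probability that $f\ne0$ under the product Gaussian measure. This quantity is
subadditive. Put
\[
(df)(x_0,\dots,x_{j+1})=\sum_{i=0}^{j+1}f(x_0,\dots,\widehat{x_i},\dots,x_{j+1}).
\]
Then $dd=0$, and the kernel of $d$ in $\SC^0$ consists of the two constants. In
higher degree we have
\begin{equation}\label{fill}
f\in\SC^j,\ j\ge1,\ df=0\quad\Longrightarrow\quad
f=dh\ \text{ for some }h\in\SC^{j-1}\text{ with }\|h\|\le\|f\|.
\end{equation}
Indeed, $df=0$ says that $f=d\big(f(y,\cdot)\big)$ for almost every $y$, and the mean
of $\|f(y,\cdot)\|$ over $y$ is $\|f\|$.

Let $\Sigma^j=\{\theta\in\R^{j+1}:|\theta|=1,\ \theta_i\ge0\}$. For
$x=(x_0,\dots,x_j)$ define
\[
u_x\colon\Sigma^j\to\R^3,\qquad u_x(\theta)=F\Big(\sum_i\theta_ix_i\Big).
\]
The restriction of $u_x$ to the face $\theta_i=0$ is the map obtained by omitting
$x_i$. For fixed $\theta$ the map $x\mapsto u_x(\theta)$ is a submersion. Hence, by
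the parametric transversality theorem \cite[Chapter~2]{GP}, if an affine subspace of
$\R^3$ is given, then for almost every $x$ the restriction of $u_x$ to each open face
of $\Sigma^j$ is transversal to it.

Let $S\subset\R^3$ be a closed non-degenerate affine simplex of codimension
$j\in\{0,1,2,3\}$. Apply transversality to the affine hulls of $S$ and of all its
faces. For almost every $x\in(\R^N)^{j+1}$ the set $u_x^{-1}(S)$ is finite, and we
define $I(S)\in\SC^j$ by
\[
I(S)(x)=\#\,u_x^{-1}(S)\mod 2 .
\]
For almost every $x\in(\R^N)^{j+2}$ the set $u_x^{-1}(S)$ is a compact
one-dimensional manifold. Its boundary is the disjoint union of its points on the
facets of $\Sigma^{j+1}$ and of the points sent to the facets of $S$. The number of
boundary points is even, so
\begin{equation}\label{stokes}
dI(S)=\sum_{S'\text{ facet of }S}I(S').
\end{equation}
The sum is empty if $S$ is a point.

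\step3 \emph{Counting intersections.}
Let $1\le j\le3$, let $\Psi$ be a smooth map from an open set $O\subset\R^3$ to a
$j$-dimensional Riemannian manifold, and let $G\subset O$ be a Borel set. We claim
that
\begin{equation}\label{count}
\E\int\#\{\theta:u_x(\theta)\in G,\ \Psi(u_x(\theta))=y\}\,dy
\le C\,\E\big[\,|d\Psi(F)|^j\,|DF|^j\,1_G(F)\big].
\end{equation}
By the area formula, the integral on the left is the integral of the Jacobian of
$\Psi\circ u_x$ over $u_x^{-1}(G)$. Fix $\theta$ and an orthonormal basis
$\theta^1,\dots,\theta^j$ of the tangent space of the sphere at $\theta$. The vectors
$\xi=\sum_i\theta_ix_i$ and $\xi_l=\sum_i\theta^l_ix_i$ are independent standard
Gaussian vectors; this is the rotation argument of Maurey and Pisier \cite{Pis}. The
Jacobian at $\theta$ is at most $|d\Psi(F(\xi))|^j\prod_l|DF(\xi)\xi_l|$. Its
conditional expectation given $\xi$ is therefore at most
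$|d\Psi(F(\xi))|^j|DF(\xi)|^j$. Integration over $\theta$ gives \eqref{count}.

\step4 \emph{Choice of a grid.}
Consider the decomposition of $\R^3$ into cubes with vertex set $\delta\Z^3$. Its
cells are vertices, edges, squares and cubes, and $b_e$ denotes the centre of the
cell $e$. There is a universal $c_1\in(0,1/10)$ such that, for any points
$a_e\in B(b_e,c_1\delta)$, the simplices $[a_{e_0},\dots,a_{e_k}]$ with
$e_0\subsetneq\dots\subsetneq e_k$ triangulate $\R^3$. Indeed, the piecewise affine
map which moves the barycentric subdivision to this position differs from the
identity by a map with small Lipschitz constant. We require $c\le c_1$.

For a cell $e$ of dimension $k$, let $I(e)\in\SC^{3-k}$ be the sum of $I(S)$ over the
simplices $S=[a_{e_0},\dots,a_{e_k}]$ with $e_k=e$. There are at most $48$ of them.
Interior facets cancel in \eqref{stokes}, and $F$ lies almost surely in exactly one
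tetrahedron. Thus
\begin{equation}\label{chain}
dI(e)=\sum_{e'\text{ facet of }e}I(e'),\qquad\qquad\sum_{Q\text{ cube}}I(Q)=1 .
\end{equation}
Since $F$ is bounded, only finitely many $I(e)$ are non-zero. We now choose the points
$a_e$, in order of increasing dimension of $e$, so that
\begin{equation}\label{hundred}
\|I(e)\|\le1/100\qquad\text{for every cell }e.
\end{equation}
As in the deformation theorem of Federer and Fleming \cite{FF}, each point is found
by averaging. Note that $I(e)$ depends only on $a_e$ and on the points attached to the
proper faces of $e$.

For a vertex $z$, take $a_z$ uniform in $G=B(z,r_z/2)$. By \eqref{count} with
$\Psi=\mathrm{id}$, H\"older's inequality and \eqref{small}, the mean of $\|I(z)\|$ is
at most
\[
Cr_z^{-3}\,\|DF\|_p^3\;\P\{F\in G\}^{1-3/p}\le Cc .
\]
We fix $c$ so that the last bound is at most $1/100$, and pick $a_z$ accordingly.

Next let $e$ have codimension $j\in\{1,2\}$, and take $a_e$ uniform in
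$B(b_e,c_1\delta)$. Each simplex $S$ occurring in $I(e)$ is the cone with apex $a_e$
over a simplex $S'$ of codimension $j+1$ which is already fixed. Let $P$ be the
orthogonal projection of $\R^3$ onto $\R^{j+1}$ which sends the affine hull of $S'$ to
$0$, and let $\Psi=P/|P|$, with values in the unit sphere $S^j$. Almost surely $u_x$
avoids the affine hull of $S'$. Every point of $S$ outside this hull lies in
$G=B(b_e,2\delta)$ and has the same image under $\Psi$ as $a_e$. The point $Pa_e$ lies
in a ball of radius $3\delta$ about $0$ and has density at most $C\delta^{-j-1}$, so
$\Psi(a_e)$ has density at most $C$ on $S^j$. Since $|d\Psi|\le C/|P|$, inequality
\eqref{count} and H\"older's inequality bound the mean of $\|I(S)\|$ by
\begin{align*}
C\,\E\big[\,|DF|^j\,|PF|^{-j}\,1_G(F)\big]
&\le C\,\|DF\|_{12}^j\Big(9A\int_G|Py|^{-12j/(12-j)}\,dy\Big)^{1-j/12}\\
&\le CL^jA\,\delta^{3-5j/4}.
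\end{align*}
The integral converges because $12j/(12-j)<j+1$, and the exponent $3-5j/4$ is
positive. Finally, for a cube $Q$ and any choice of $a_Q$ we have
$\|I(Q)\|\le CA\delta^3$. Hence \eqref{hundred} can be achieved if
$\delta\le\delta_0(A,L)$.

\step5 \emph{Filling.}
For a function $h$ on cells, write $h(\partial e)$ for the sum of its values on the
facets of $e$. By induction on the dimension we construct, for each cell $e$ of
codimension $j\ge1$, an element $h(e)\in\SC^{j-1}$ such that
\[
dh(e)=I(e)+h(\partial e),\qquad\|h(e)\|\le\|I(e)+h(\partial e)\|.
\]
This is possible by \eqref{fill}. Indeed, the induction hypothesis and \eqref{chain}
give
\begin{equation}\label{cocycle}
d\big(I(e)+h(\partial e)\big)=I(\partial e)+I(\partial e)+h(\partial\partial e)=0 .
\end{equation}
Only finitely many $h(e)$ are non-zero. By \eqref{hundred}, $\|h(e)\|$ is at most
$1/100$ for vertices, $3/100$ for edges and $13/100$ for squares.

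Identity \eqref{cocycle} also holds for a cube $Q$. So $I(Q)+h(\partial Q)\in\SC^0$ is
a constant. Its norm is at most $(1+6\cdot13)/100<1$, so it vanishes. We sum over all
cubes. Each square occurs twice, and \eqref{chain} gives
\[
1=\sum_QI(Q)=\sum_Qh(\partial Q)=0 .
\]
This contradiction proves the theorem.
\end{proof}

\section{Perforated manifolds of positive curvature}\label{S3}

On a compact Riemannian manifold, $\mu$ denotes the normalized volume. On a weighted
manifold with probability measure $\mu=e^{-f}\vol_g$ we write
$\Ric_\mu=\Ric+\Hess f$. Let $\B$ be the open unit ball of $\R^3$, and let $\gamma_3$
be the standard Gaussian measure on $\R^3$.

\begin{thm}\label{Tholes}
There is $a_0\in(0,1/2]$ such that the following holds for $0<a\le a_0$.

{\rm a)} Let $d\ge5$ and let $Z\subset\B$ be finite. There is $\ell\in(0,1)$ such that
every choice of radii $\rho_z\in(0,\ell)$, $z\in Z$, determines a continuous function
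$\omega\colon\overline\B\to(0,1]$ and, for all sufficiently small $\kappa>0$, a smooth
metric $g$ on $S^d$ with $\Ric\ge g$ and a map $\Pi$ from $S^d$ onto $\overline\B$,
with these properties.
\begin{itemize}
\item[(i)] On $B(z,\rho_z/2)$ we have $\omega\le(\rho_z/\ell)^a$. Outside
$B(z,\rho_z)$ the function $\omega$ does not depend on $\rho_z$.
\item[(ii)] For all $x,x'\in S^d$,
\[
\tfrac12|\Pi x-\Pi x'|\le\dist(x,x')\le2|\Pi x-\Pi x'|+4\kappa .
\]
Moreover $\Pi$ has a smooth $2$-Lipschitz right inverse $\sigma\colon\B\to S^d$.
\item[(iii)] The density of the image measure $\Pi_*\mu$ lies between
$\vartheta_\kappa\,\omega/30$ and $2\omega$. Here $0\le\vartheta_\kappa\le1$, and
$\vartheta_\kappa\to1$ pointwise in $\B$ as $\kappa\to0$.
\end{itemize}

{\rm b)} Let $\eta\in(0,1/2]$ satisfy $e^{-2a}\ge1-\eta$, and let $Z\subset\R^3$ be
finite. There is $\ell\in(0,1)$ such that for every $\rho\in(0,\ell)$ there are a
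smooth metric $g$ and a probability measure $\mu$ with smooth positive density on
$\R^3$ satisfying
\begin{equation}\label{near}
(1-\eta)\,g_{\rm eucl}\le g\le g_{\rm eucl},\qquad\mu\le(1+\eta)\,\gamma_3,\qquad
\Ric_\mu\ge(1-\eta)\,g,
\end{equation}
and $\mu\le2(\rho/\ell)^a\gamma_3$ on each ball $B(z,\rho)$, $z\in Z$.
\end{thm}

\begin{definition}
We call these spaces \emph{perforated} at $Z$, with exponent $a$.
\end{definition}

\begin{remark}
What matters is the order of the parameters. The exponent $a$ does not depend on $Z$,
and the radii are chosen after $\ell$. The holes can therefore be made arbitrarily
deep at no further cost in curvature.
\end{remark}

\begin{proof}[Proof of Theorem~\textup{\ref{Tholes}}]
Let $g_0$ be the metric of $\R^3$ or of the unit sphere $S^3$. In polar coordinates
about a point, $g_0=dr^2+\phi_0(r)^2g_{S^2}$ with $\phi_0=r$ or $\phi_0=\sin r$. We
have $\Ric_{g_0}=Kg_0$ with $K=0$ or $K=2$ respectively.

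\step1 \emph{One hole.}
Fix smooth convex functions $k_\pm\colon\R\to[0,\infty)$ with $k_\pm''\le1/10$ as
follows. The function $k_-$ vanishes on $[0,\infty)$ and has slope $-2$ near
$-\infty$. The function $k_+$ vanishes on $(-\infty,0]$ and has slope $1/10$ near
$+\infty$. Fix also a smooth $\chi\colon\R\to[0,1]$ equal to $1$ on $(-\infty,1/2]$
and to $0$ on $[1,\infty)$. For $0<\rho<\ell<r_0/2<1/2$ put
\begin{gather*}
w(r)=a\,\chi(r/r_0)\exp\Big(-k_-\big(\log(r/\rho)\big)-k_+\big(\log(r/\ell)\big)\Big),\\
v(r)=-\int_r^\infty w(s)\,\frac{ds}{s},\qquad
g_1=dr^2+\phi(r)^2g_{S^2},\qquad\phi=\phi_0\,e^{-w}.
\end{gather*}
Near $r=0$ the function $w$ is a multiple of $r^2$, so $g_1$ and $v$ are smooth. For
$r\ge r_0$ we have $g_1=g_0$ and $v=0$. Since $0\le w\le a$, with $w=a$ on
$[\rho,\ell]$,
\begin{equation}\label{basic}
e^{-2a}g_0\le g_1\le g_0,\qquad v\le0,\qquad e^{v}\le(\rho/\ell)^a\ \text{ on }\{r\le\rho\}.
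\end{equation}
On $\{r\ge\rho\}$ the functions $w$ and $v$ do not depend on $\rho$. On the annulus
$\{r_0/2\le r\le r_0\}$ they tend to $0$, with all derivatives, as $\ell\to0$.

\step2 \emph{Curvature of a hole.}
We show that there are universal $a_0,r_*>0$ such that, for $a\le a_0$ and
$r_0\le r_*$,
\begin{equation}\label{gain}
\SR:=\Ric_{g_1}-\Hess_{g_1}v-\tfrac12\,dv\otimes dv\ \ge\ \Big(K+\frac{w}{2r^2}\Big)g_1
\qquad\text{on }\{0<r\le r_0/2\}.
\end{equation}
The radial and tangential eigenvalues of $\SR$ with respect to $g_1$ are
\[
\lambda_{\rm rad}=-2\frac{\phi''}{\phi}-v''-\frac{v'^2}{2},\qquad
\lambda_{\rm tan}=-\frac{\phi''}{\phi}+\frac{1-\phi'^2}{\phi^2}-v'\,\frac{\phi'}{\phi}.
\]
Let a dot denote $r\,d/dr$. On the region considered, $\beta=\dot w/w$ satisfies
$-1/10\le\beta\le2$ and $|\dot\beta|\le1/10$, and $\ddot w=(\beta^2+\dot\beta)w$. Write
$\mathcal E$ for terms bounded by a universal multiple of $w^2+r^2w$. Using
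$r\phi_0'/\phi_0=1+O(r^2)$ we find
\begin{gather*}
r\frac{\phi'}{\phi}=r\frac{\phi_0'}{\phi_0}-\dot w,\qquad
r^2\frac{\phi''}{\phi}=r^2\frac{\phi_0''}{\phi_0}-\ddot w-\dot w+\mathcal E,\qquad
\frac{r^2}{\phi^2}=\frac{r^2}{\phi_0^2}+2w+\mathcal E,\\
rv'=w,\qquad r^2v''=\dot w-w .
\end{gather*}
Therefore
\begin{align*}
r^2(\lambda_{\rm rad}-K)&=2\ddot w+\dot w+w+\mathcal E
=(2\beta^2+\beta+1+2\dot\beta)\,w+\mathcal E,\\
r^2(\lambda_{\rm tan}-K)&=\ddot w+3\dot w+w+\mathcal E
=(\beta^2+3\beta+1+\dot\beta)\,w+\mathcal E.
\end{align*}
Both brackets are at least $3/5$. For small $a_0$ and $r_*$ we have
$|\mathcal E|\le w/10$, and \eqref{gain} follows.

\step3 \emph{Proof of} b).
Choose $r_0\le r_*$ so that the balls $B(z,r_0)$, $z\in Z$, are disjoint and have
total $\gamma_3$-measure at most $\eta/2$. Perform Step~1 in each of them, and call the
resulting metric $g$. With $V(x)=|x|^2/2$, let $\mu$ be the normalization of
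$e^{v-V}\vol_g$. This measure is proportional to $e^{v-2w}\gamma_3$, whose total mass
is at least $1-\eta/2$. So the bounds on $g$ and $\mu$ follow from \eqref{basic}.

It remains to bound $\Ric_\mu\ge\SR+\Hess_gV$. Outside the balls, $\Ric_\mu=g$. On
$\{0<r\le r_0/2\}$ the tensor $g-g_0=(e^{-2w}-1)(g_0-dr^2)$ has first derivatives
$O(w/r)$ in Cartesian coordinates, and so the Christoffel symbols of $g$ are $O(w/r)$.
Hence, in the ball about $z$,
\[
\Hess_gV\ge\big(1-C(1+|z|)\,w/r\big)\,g
\]
with $C$ universal. If $r_0$ is small enough in terms of $Z$, the gain in
\eqref{gain} absorbs the error, and $\Ric_\mu\ge g$ there. On the annuli,
$\Ric_\mu\ge(1-\eta)g$ once $\ell$ is small, whatever the value of $\rho$.

\step4 \emph{Proof of} a).
Let $q=d-3\ge2$. Let $S^3_+=\{(x',h)\in S^3\subset\R^3\times\R:h\ge0\}$ be the closed
hemisphere. The stereographic projection $s(x',h)=x'/(1+h)$ maps it onto
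$\overline\B$, and is conformal with factor between $1/2$ and $1$. Choose $r_0\le r_*$
so that the closed balls of radius $r_0$ about the points $s^{-1}(z)$, $z\in Z$, are
disjoint, lie in $\{h>0\}$, and cover at most a quarter of the volume $\pi^2$ of
$S^3_+$. Perform Step~1 in these balls, with radii $\rho_z$. By \eqref{gain} and the
end of Step~1, we can fix $\ell$, independently of the $\rho_z$, so that
$\SR\ge\frac32g_1$ on $S^3_+$. Put $\omega=e^v\circ s^{-1}$. Then (i) follows from
Step~1.

Write $S^d=\{(x',y)\in\R^3\times\R^{q+1}:|x'|^2+|y|^2=1\}$, and project it onto
$S^3_+$ by $h=|y|$. Let $\Pi$ be the composition of this projection with $s$. The round
metric of $S^d$ is $g_0+h^2g_{S^q}$. We define
\[
g=g_1+\psi^2g_{S^q},\qquad\psi=e^{v/q}\,\psi_\kappa(h),\qquad
\psi_\kappa(h)=\frac{\kappa h}{\sqrt{\kappa^2+h^2}} .
\]
Near $\{y=0\}$ this is the round metric minus
$\big(|y|^2|dy|^2-\langle y,dy\rangle^2\big)/(\kappa^2+|y|^2)$. So $g$ is a smooth
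metric on $S^d$.

On $\{h>0\}$ the Ricci tensor of this warped product has no mixed terms. Its
horizontal part and its vertical eigenvalue are \cite[9.106]{Bes}
\[
\Ric_{g_1}-q\,\frac{\Hess\psi}{\psi}\qquad\text{and}\qquad
(q-1)\,\frac{1-|\nabla\psi|^2}{\psi^2}-\frac{\Delta\psi}{\psi},
\]
where derivatives are taken with respect to $g_1$.

Outside the balls we have $\psi=\psi_\kappa(h)$ and $\Hess h=-hg_0$. As $\psi_\kappa$
is increasing and concave, $\Hess\psi\le0$. Moreover
\[
|\nabla\psi|^2\le\psi_\kappa'(h)^2=\frac{\kappa^6}{(\kappa^2+h^2)^3}
\le\frac{\kappa^2}{\kappa^2+h^2}=1-\frac{\psi^2}{\kappa^2}.
\]
So the horizontal part is at least $2g_1$, and the vertical eigenvalue is at least
$\kappa^{-2}$.

On the closed balls, $\psi/\kappa\to e^{v/q}$ with all derivatives as $\kappa\to0$. The
horizontal part converges uniformly to
\[
\Ric_{g_1}-\Hess v-\tfrac1q\,dv\otimes dv\ \ge\ \SR\ \ge\ \tfrac32g_1,
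\]
and the vertical eigenvalue tends uniformly to $+\infty$. Hence $\Ric\ge g$ for small
$\kappa$ on $\{h>0\}$, and on $S^d$ by continuity.

Property (ii) follows from \eqref{basic}, from $e^a\le2$ and from the fact that the
fibres have diameter at most $\pi\kappa$. A right inverse $\sigma$ is obtained by
fixing a point of $S^q$. For (iii), put
$\vartheta_\kappa=(\psi_\kappa(h)/\kappa)^q$. The image of $\mu$ on $S^3_+$ is the
normalization of $e^{v-2w}\vartheta_\kappa\vol_{g_0}$. For small $\kappa$ the total
mass of the latter measure is between $\pi^2/2$ and $\pi^2$. The Jacobian of $s^{-1}$
is between $1$ and $8$. Since $16/\pi^2\le2$ and $e^{-2a}/\pi^2\ge1/30$, we get (iii).
\end{proof}

\section{Application to transport maps}\label{S4}

Let $T$ be a measurable map from a Gaussian space to a Riemannian manifold $M$. We put
\[
\|DT\|_p=\sup\big\{\|D(f\circ T)\|_p:\ f\colon M\to\R\text{ is $1$-Lipschitz}\big\},
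\]
with the value $+\infty$ if some $f\circ T$ does not belong to $\DD^{1,p}$. For a map
which is differentiable in the sense of Malliavin, this is at most the $L^p$ norm of
the operator norm of its derivative. If $T$ is $L$-Lipschitz along $H$, that is, if
$\dist(T(x+h),T(x))\le L|h|_H$, then $\|DT\|_p\le L$ for all finite $p$
\cite[Section~5.11]{Bog}.

For $0<a\le a_0$ let $p(a)=\max(12,\,4+9/a)$, and let $p_0=p(a_0)$. With $p=p(a)$ we
have
\begin{equation}\label{expo}
(3+a)(1-3/p)>3 .
\end{equation}

\begin{thm}\label{Tmain}
{\rm a)} For every $d\ge5$ and every $L\ge1$ there is a smooth metric $g$ on $S^d$ with
$\Ric\ge g$ and the following property. Every map $T$ from a Gaussian space to $S^d$
whose law is bounded by $L\mu$ satisfies
\[
\|DT\|_{p_0}>L .
\]
In particular, $\mu$ is not an $L$-Lipschitz image of a Gaussian measure of any
dimension.

{\rm b)} For every $\eta\in(0,1/2]$ there is $p<\infty$ such that for every $L\ge1$ there
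is a smooth weighted manifold $(\R^3,g,\mu)$ satisfying \eqref{near} and the following
property. Every map $T$ from a Gaussian space to $\R^3$ whose law is bounded by $L\mu$
satisfies $\|DT\|_p>L$.
\end{thm}

\begin{remark}
Taking products with Gauss space extends the conclusion of b) to $\R^d$ for all $d\ge3$.
After rescaling the metric we have $\Ric_\mu\ge g$. So Milman's conjecture for weighted
metrics on $\R^d$ fails with every constant. By \cite{BL}, the spaces in b) satisfy the
Gaussian isoperimetric inequality with a constant as close to the optimal one as we
wish.
\end{remark}

\begin{proof}[Proof of Theorem~\textup{\ref{Tmain}}]
a) Let $a=a_0$ and $p=p_0$. Choose $\delta\le\delta_0(2L,6L)$ such that $\delta^{-2}$ is
not an integer. Then no point of $\delta\Z^3$ lies on $\partial\B$. We perforate $S^d$
at $Z=\delta\Z^3\cap\B$, with all radii equal to some $\rho<\min(\ell,c\delta)$. By
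\eqref{expo} we can take $\rho$ so small that
\begin{equation}\label{choice}
\big(2L\,\rho^3(\rho/\ell)^a\big)^{1-3/p}<c\,\big(\rho/(12L)\big)^3 .
\end{equation}

Suppose that the law of $T$ is bounded by $L\mu$ and that $\|DT\|_p\le L$. Put
$F=\Pi\circ T$. By (ii) and (iii) of Theorem~\ref{Tholes}, $\|DF\|_p\le6L$ and the
density of $F$ is at most $2L$. Let $z\in\delta\Z^3$ be the point given by
Theorem~\ref{Tdens}. As $F$ takes values in $\overline\B$, inequality \eqref{lower}
forces $z\in Z$. But then (i) and (iii) give
\[
\P\{|F-z|<\rho/2\}\le2L\,\rho^3(\rho/\ell)^a .
\]
By \eqref{choice}, this contradicts \eqref{lower} at $r=\rho/2$, with $6L$ in place of
$L$.

b) Choose $a\le a_0$ with $e^{-2a}\ge1-\eta$, and let $p=p(a)$ and
$\delta=\delta_0(2L,6L)$. Let $Z$ be the finite set of points $z\in\delta\Z^3$ such that
\[
\big(2L\,\gamma_3(B(z,c\delta))\big)^{1-3/p}\ge c\,\big(c\delta/(6L)\big)^3 .
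\]
Perforate $\R^3$ at $Z$, with $\rho<\min(\ell,c\delta)$ satisfying \eqref{choice}.
Suppose that the law of $T$ is bounded by $L\mu$ and that $\|DT\|_p\le L$. The
coordinate functions are $2$-Lipschitz for $g$, so Theorem~\ref{Tdens} applies to $F=T$
with the constants $2L$ and $6L$. Inequality \eqref{lower} at $r=c\delta$ shows that the
point it provides belongs to $Z$. At $r=\rho/2$ we reach the same contradiction as
before.
\end{proof}

\begin{cor}
For every $d\ge5$ and every $L$ there is a metric on $S^d$ with $\Ric\ge g$ whose
normalized volume is not an $L$-Lipschitz image of the uniform measure on the round
sphere of dimension $N$ and radius $\sqrt{N-1}$, for any $N\ge2$.
\end{cor}

For $N=d$, after rescaling, this says that Milman's conjecture for spheres fails with
every constant.

\begin{proof}
By Theorem~\ref{Tmain} it suffices to find a map $T_N$ from a Gaussian space to the
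round sphere, with uniform law, such that $\|DT_N\|_{p_0}$ is bounded in $N$. For
$N\ge2p_0$ take $T_N(x)=\sqrt{N-1}\,x/|x|$ on $\R^{N+1}$. Its derivative has norm
$\sqrt{N-1}/|x|$, which is bounded in $L^{p_0}$ uniformly in $N$.

For each of the finitely many smaller $N$, use the rotationally symmetric map from
$\R^N$ which sends the radius $r$ to the polar angle $\Theta(r)$ with the same quantile.
We have $\Theta'(r)=C_Nr^{N-1}e^{-r^2/2}/\sin^{N-1}\Theta(r)$. Near $0$, $\Theta(r)$ is
of order $r$. Near infinity, $(\pi-\Theta)^N$ is of order $r^{N-2}e^{-r^2/2}$. So
$\Theta'$ and $\sin\Theta/r$ are bounded, and the map is Lipschitz.
\end{proof}

Let $P_t(x,\cdot)$ be the law at time $t$ of Brownian motion, with generator
$\Delta/2$, started at $x$. If $\Ric\ge g$, the upper bound of Li and Yau \cite{LY} and
the theorems of Bishop--Gromov and Myers give
\begin{equation}\label{heat}
P_t(x,\cdot)\le\frac{C(d)}{\mu\{y:\dist(x,y)<\sqrt t\,\}}\,\mu\le C(d,t)\,\mu .
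\end{equation}
Theorem~\ref{Tmain} therefore has the following consequence.

\begin{cor}
For every $d\ge5$, $t>0$ and $L$ there is a metric on $S^d$ with $\Ric\ge g$ such that,
for every $x$, every Wiener functional $X_t$ with law $P_t(x,\cdot)$ satisfies
$\|DX_t\|_{p_0}>L$.
\end{cor}

This covers the solutions of all stochastic differential equations for Brownian motion,
with any amount of redundant noise. For the gradient equation, the conditional
expectation of the derivative given the path is bounded in terms of Ricci curvature
\cite{ELL}. No choice of equation gives such a bound before conditioning.

Fathi, Mikulincer and Shenfeld \cite{FMS} construct Lipschitz maps from the reference
measure of a positively curved manifold to its log-Lipschitz perturbations. Their
constants involve the full curvature tensor. The next result shows that a lower Ricci
bound would not suffice, whatever the construction.

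\begin{thm}\label{Ttilt}
For every $d\ge5$ and every $L\ge1$ there are a metric on $S^d$ with $\Ric\ge g$ and a
$1$-Lipschitz function $f$ such that no $L$-Lipschitz map of $S^d$ to itself pushes
$\mu$ forward to $\nu=e^f\mu/\!\int e^fd\mu$.
\end{thm}

\begin{proof}
We use holes of different depths, which a transport map will have to fix. Take $a=a_0$
and $f=\Pi_1/2$, where $\Pi_1$ is the first coordinate of $\Pi$. Then $\nu\le e\mu$. On
any perforated sphere the law of $\Pi_1$ under $\mu$ has density at most $2\pi$. Hence
\begin{equation}\label{shift}
\int\Pi_1\,d\nu-\int\Pi_1\,d\mu=\frac{\Cov_\mu(\Pi_1,e^f)}{\int e^fd\mu}
\ge\frac{\Var_\mu\Pi_1}{2e}\ge c_2
\end{equation}
with a universal $c_2\in(0,1)$. Let $\delta=c_2/(8L)$ and $\varepsilon=\delta/(20L)$, and
let $Z=\{z_1,\dots,z_m\}$ be a maximal $\delta$-separated subset of $\B$.

We choose radii $\rho_i<\min(\ell,\varepsilon/2)$ in the order $i=m,m-1,\dots,1$. Let
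$\lambda_i>0$ be the minimum of $\omega$ outside the balls $B(z_j,\varepsilon/2)$,
$j\le i$. By (i), it depends only on $\rho_{i+1},\dots,\rho_m$. With $s_i=\rho_i/(20L)$,
we can therefore take $\rho_i$ so small that
\begin{equation}\label{depth}
3\rho_i^3(\rho_i/\ell)^a<\lambda_is_i^3/120 .
\end{equation}
Then choose $\kappa$ so small that, for all $i$ and all $y\in\overline\B$,
\[
4\kappa\le s_i,\qquad\int_{B(y,s_i)\cap\B}\vartheta_\kappa\ge s_i^3/4 .
\]

Suppose that $T$ is $L$-Lipschitz and $T_*\mu=\nu$. Its image is compact and has full
measure, so $T$ is onto. Choose $x_i$ with $\Pi Tx_i=z_i$, and put $y_i=\Pi x_i$. By
(ii), $T$ maps $\Pi^{-1}B(y_i,s_i)$ into $\Pi^{-1}B(z_i,\rho_i/2)$. So, by (i) and
(iii),
\[
\mu\big(\Pi^{-1}B(y_i,s_i)\big)\le e\,\mu\big(\Pi^{-1}B(z_i,\rho_i/2)\big)
\le3\rho_i^3(\rho_i/\ell)^a .
\]
If we had $|y_i-z_j|\ge\varepsilon$ for all $j\le i$, the left side would be at least
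$\lambda_is_i^3/120$ by (iii), contrary to \eqref{depth}. Thus $|y_i-z_j|<\varepsilon$
for some $j\le i$.

We show by induction on $i$ that $j=i$. If $j<i$, then $|y_j-z_j|<\varepsilon$, so
$\dist(x_i,x_j)\le5\varepsilon$. It follows that $|z_i-z_j|\le10L\varepsilon=\delta/2$,
which is false.

Finally, for any $x\in S^d$ there is $i$ with $|\Pi x-z_i|\le\delta$. Then
$\dist(x,x_i)\le3\delta$, and so $|\Pi Tx-\Pi x|\le7L\delta<c_2$. This contradicts
\eqref{shift}.
\end{proof}

\section{Horizontal diffusion with three parameters}\label{S5}

On a compact manifold with $\Ric\ge0$, the horizontal diffusion of \cite{ACT} turns a
$1$-Lipschitz $C^1$ curve $\varphi$ into a random $1$-Lipschitz curve $u\mapsto X_t(u)$
such that $X_t(u)$ has law $P_t(\varphi(u),\cdot)$ for each $u$. We now replace the
parameter interval by a cube. We ask only for the laws at one fixed time, and for one
moment of the derivative.

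\begin{thm}\label{Tflow}
For every $d\ge5$, $t>0$ and $L\ge1$ there are a metric on $S^d$ with $\Ric>0$, a cube
$Q\subset\R^3$ and a smooth $1$-Lipschitz map $\varphi\colon Q\to S^d$ with the following
property. Let $X\colon Q\to S^d$ be a random map which is almost surely Lipschitz, and
such that $X(u)$ has law $P_t(\varphi(u),\cdot)$ for each $u\in Q$. Then
\[
\frac1{|Q|}\int_Q\E\,|\partial_uX(u)|^{p_0}\,du>L^{p_0}.
\]
\end{thm}

\begin{remark}
Adding dummy variables gives the same conclusion for any number of parameters larger
than three. We do not know what happens with two parameters. A surface in general
position misses the centres of our holes, so another mechanism would be needed.
\end{remark}

\begin{proof}[Proof of Theorem~\textup{\ref{Tflow}}]
Multiplying distances in $S^d$ and in $Q$ by $\lambda$, and time by $\lambda^2$, leaves
the statement unchanged. It is thus enough to prove it for one value of $t$, which may
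depend on $d$ and $L$. Let $p=p_0$, and perforate $S^d$ at the single point $0$, with
exponent $a=a_0$ and radius $\rho<1/4$. Put $Q=[-1/2,1/2]^3$ and
$\varphi(u)=\sigma(u/2)$.

Suppose that $X$ has the prescribed laws and that $\int_Q\E|\partial_uX|^p\,du\le L^p$.
Put $Y(u)=\Pi X(u)-u/2$. The Laplacian comparison theorem gives
$\E\dist(X(u),\varphi(u))^2\le td$. By (ii) it follows that
\[
\E\int_Q|Y|^2\,du\le4td,\qquad\E\int_Q|\partial_uY|^p\,du\le(3L)^p .
\]
So, on an event $\Omega_0$ of probability at least $1/2$, we have
$\|Y\|_{L^2(Q)}^2\le16td$ and $\|\partial_uY\|_{L^p(Q)}\le12L$. By Morrey's inequality,
on $\Omega_0$ the map $Y$ is H\"older continuous with exponent $1-3/p$ and constant $CL$.
We can therefore fix $t$, depending only on $d$ and $L$, so that $\sup_Q|Y|<1/8$ on
$\Omega_0$.

On this event, for each $y\in B(0,1/8)$ the map $u\mapsto2(y-Y(u))$ sends $Q$ into
itself, and it has a fixed point by Brouwer's theorem. Thus $\Pi\circ X$ covers the ball
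$G=B(0,\rho/2)$. The area formula and H\"older's inequality give
\[
\tfrac12|G|\le\E\int_Q\big(2|\partial_uX|\big)^3\,1_G(\Pi X(u))\,du
\le8L^3\,\sup_{u\in Q}\P\{\Pi X(u)\in G\}^{1-3/p}.
\]
By \eqref{heat}, (i) and (iii), the last probability is at most
$C(d,t)\,\rho^3(\rho/\ell)^a$. Hence
\[
\rho^3\le C(d,L)\,\big(\rho^3(\rho/\ell)^a\big)^{1-3/p}.
\]
Neither $C(d,L)$ nor $\ell$ depends on $\rho$. By \eqref{expo} this inequality is false
for small $\rho$, and for such $\rho$ the perforated sphere has the required property.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACT} M.~Arnaudon, K.~A. Coulibaly and A.~Thalmaier, \emph{Horizontal diffusion
in $C^1$ path space}, S\'eminaire de Probabilit\'es XLIII, Lecture Notes in Math. 2006,
Springer, 2011, 73--94.

\bibitem{Ary} S.~Aryan, \emph{Spectral obstructions to contracting transport maps},
preprint, 2026.

\bibitem{BGL} D.~Bakry, I.~Gentil and M.~Ledoux, \emph{Analysis and geometry of Markov
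diffusion operators}, Springer, 2014.

\bibitem{BL} D.~Bakry and M.~Ledoux, \emph{L\'evy--Gromov's isoperimetric inequality for
an infinite dimensional diffusion generator}, Invent. Math. \textbf{123} (1996),
259--281.

\bibitem{Bes} A.~L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Bog} V.~I. Bogachev, \emph{Gaussian measures}, Amer. Math. Soc., 1998.

\bibitem{Caf} L.~A. Caffarelli, \emph{Monotonicity properties of optimal transportation
and the FKG and related inequalities}, Comm. Math. Phys. \textbf{214} (2000), 547--563.

\bibitem{DKW} D.~Dotterrer, T.~Kaufman and U.~Wagner, \emph{On expansion and topological
overlap}, Geom. Dedicata \textbf{195} (2018), 307--317.

\bibitem{ELL} K.~D. Elworthy, Y.~Le~Jan and X.-M. Li, \emph{On the geometry of diffusion
operators and stochastic flows}, Lecture Notes in Math. 1720, Springer, 1999.

\bibitem{FMS} M.~Fathi, D.~Mikulincer and Y.~Shenfeld, \emph{Transportation onto
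log-Lipschitz perturbations}, Calc. Var. Partial Differential Equations \textbf{63}
(2024).

\bibitem{FF} H.~Federer and W.~H. Fleming, \emph{Normal and integral currents}, Ann. of
Math. \textbf{72} (1960), 458--520.

\bibitem{Gro} M.~Gromov, \emph{Singularities, expanders and topology of maps. Part~2:
From combinatorics to topology via algebraic isoperimetry}, Geom. Funct. Anal.
\textbf{20} (2010), 416--526.

\bibitem{GP} V.~Guillemin and A.~Pollack, \emph{Differential topology}, Prentice-Hall,
1974.

\bibitem{HNW} E.~Hupp, A.~Naber and K.-H. Wang, \emph{Lower Ricci curvature and
nonexistence of manifold structure}, Geom. Topol. \textbf{29} (2025).

\bibitem{KM} Y.-H. Kim and E.~Milman, \emph{A generalization of Caffarelli's contraction
theorem via (reverse) heat flow}, Math. Ann. \textbf{354} (2012), 827--862.

\bibitem{LY} P.~Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger
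operator}, Acta Math. \textbf{156} (1986), 153--201.

\bibitem{MS} D.~Mikulincer and Y.~Shenfeld, \emph{The Brownian transport map}, Probab.
Theory Related Fields \textbf{190} (2024), 379--444.

\bibitem{Mil} E.~Milman, \emph{Spectral estimates, contractions and hypercontractivity},
J. Spectr. Theory \textbf{8} (2018), 669--714.

\bibitem{Pis} G.~Pisier, \emph{Probabilistic methods in the geometry of Banach spaces},
Probability and analysis (Varenna, 1985), Lecture Notes in Math. 1206, Springer, 1986,
167--241.

\bibitem{Ser} J.~Serres, \emph{Contractive transport maps from $\mathbb S^2$ to nearly
spherical surfaces with positive Ricci curvature}, preprint, 2025.

\end{thebibliography}

\end{document}
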